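\documentclass[12pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Thrm}{Theorem}[section]
\newtheorem{Cor}[Thrm]{Corollary}
\newtheorem{Lem}[Thrm]{Lemma}
\newtheorem{Prop}[Thrm]{Proposition}
\newtheorem{Constr}[Thrm]{Construction}
\newtheorem{conjecture}[Thrm]{Conjecture}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Span}{\operatorname{Span}}

\begin{document}

\title[Toric $2$-Fano manifolds and large minimal $\PP$-dimension]
{Short proofs for toric $2$-Fano manifolds\\ and large minimal projective bundle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

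\begin{abstract}
Araujo, Beheshti, Castravet, Jabbusch, Makarova, Mazzon and Viswanathan classified
the toric Fano $n$-folds $X$ whose minimal projective bundle dimension $m(X)$ is at
least $n-2$, and proved that $\PP^n$ is the only toric $2$-Fano manifold with
$m(X)\in\{1,n-2,n-1,n\}$. We give short proofs of both results. The classification
is deduced from the convexity of the Fano polytope, with no appeal to Mori theory
or to earlier classifications. The second result is obtained by adding up Hodge
index inequalities on finitely many ruled surfaces. That argument works for every
value of $m(X)$, so every toric $2$-Fano manifold is a projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex projective manifold is Fano when its first Chern class is positive.
De Jong and Starr \cite{dJS06,dJS07} proposed to impose positivity on the second
Chern character too, in order to produce rational surfaces in the way that the Fano
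condition produces rational curves. A Fano manifold $X$ of dimension at least $2$ is
called \emph{$2$-Fano} if $\ch_2(X)\cdot S>0$ for all surfaces $S\subset X$.
Examples are scarce, and the search among toric varieties has produced only
projective spaces. There are no others in dimension at most $8$
\cite{Nob11,Sat12,SSS21}, among the toric manifolds with an extremal contraction of
fiber type \cite{Sat16}, or in Picard rank at most $3$ \cite{SS20}.

\begin{conjecture}(\cite[Conjecture 4.3]{SSS21})\label{conj}
Every toric $2$-Fano manifold is a projective space.
\end{conjecture}

The fan of a projective toric manifold $X$ always has a primitive relation
$x_0+\dots+x_m=0$, which makes an open subset of $X$ into a $\PP^m$-bundle.
Araujo, Beheshti, Castravet, Jabbusch, Makarova, Mazzon and Viswanathan \cite{ABC}
call the least such $m$ the \emph{minimal projective bundle dimension} $m(X)$, and
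prove Conjecture~\ref{conj} in dimension $n$ when $m(X)\in\{1,n-2,n-1,n\}$
\cite[Theorem 1.2, Corollary 1.5]{ABC}. For $m(X)=1$ they use results of Casagrande
\cite{Cas03} to blow $X$ down until the bundle structure is defined in codimension
one, and then follow $\ch_2$ through the blowups.\footnote{As we recall it, a later
preprint by the same authors, \emph{On the classification of toric $2$-Fano
manifolds: generic $\PP^2$-bundles}, extends this method to $m(X)=2$. We have not
been able to consult it, and nothing here depends on it.}
For $m(X)\geq n-2$ they bound the Picard rank by $3$ and apply \cite{SS20}.

We replace both arguments with a single computation, which needs neither a
restriction on $m(X)$ nor the Fano condition.

\begin{Thrm}\label{thm:ch2}
Let $X\not\simeq\PP^n$ be a smooth projective toric variety of dimension $n\geq2$.
Then $\ch_2(X)\cdot S\leq0$ for some surface $S\subset X$. In particular,
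Conjecture~\ref{conj} holds.
\end{Thrm}

To our knowledge, the statement is new in this generality. Testing $\ch_2$ on a
surface ruled by lines of a projective bundle is an established idea
\cite{dJS06,Nob12,Sat16,ABC}. The difference here is that we let the bundle
degenerate, instead of modifying $X$, and that we sum over the surfaces swept out
by all the coordinate lines of $\PP^m$. The Hodge index theorem then accounts for
the degenerate fibers, whatever they are.

We next reprove the classification results of \cite{ABC}. They are stated there
for $n\geq6$ when $m(X)=n-2$; the proof below includes $n=5$.

\begin{Thrm}(cf.\ \cite[Theorem 1.3]{ABC})\label{thm:rho}
Let $X$ be a toric Fano manifold of dimension $n$ with $m(X)\geq3$, having a
primitive relation $x_0+\dots+x_{n-2}=0$. Then no other primitive relation of $X$
is centrally symmetric, $m(X)=n-2$, and $\rho(X)\leq3$.
\end{Thrm}

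\begin{Thrm}(cf.\ \cite[Theorem 1.4]{ABC})\label{thm:class}
Up to isomorphism, the toric Fano manifolds $X$ of dimension $n$ with the given
value of $m(X)$ are exactly the following.
\begin{itemize}
\item[(a)] $m(X)=n$: the projective space $\PP^n$.
\item[(b)] $m(X)=n-1$, $n\geq3$: the blowup of $\PP^n$ along a linear $\PP^{n-2}$.
\item[(c)] $m(X)=n-2$, $n\geq5$: eight pairwise nonisomorphic varieties
$X_1,\dots,X_8$. The first six are the bundles of rank one quotients
\begin{align*}
X_1&=\PP_{\PP^2}\big(\cO(1)\oplus\cO^{n-2}\big), &
X_4&=\PP_{\PP^1\times\PP^1}\big(\cO(1,1)\oplus\cO^{n-2}\big),\\
X_2&=\PP_{\PP^2}\big(\cO(1)^{\oplus2}\oplus\cO^{n-3}\big), &
X_5&=\PP_{\PP^1\times\PP^1}\big(\cO(1,0)\oplus\cO(0,1)\oplus\cO^{n-3}\big),\\
X_3&=\PP_{\PP^2}\big(\cO(2)\oplus\cO^{n-2}\big), &
X_6&=\PP_{\FF_1}\big(\cO(e+f)\oplus\cO^{n-2}\big),
\end{align*}
where $e$ and $f$ are the negative section and a fiber of $\FF_1$. For the last
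two, view $X_1$ as the blowup of $\PP^n$ along a linear subspace
$L\simeq\PP^{n-3}$, with exceptional divisor $E$. Let $H$ and $H'$ be the strict
transforms of a hyperplane containing $L$ and of one not containing $L$. Then $X_7$
and $X_8$ are the blowups of $X_1$ along $H\cap E$ and $H\cap H'$, respectively.
The Picard rank is $2$ for $X_1,X_2,X_3$ and $3$ for the others.
\end{itemize}
\end{Thrm}

Parts (a) and (b) go back to Chen, Fu and Hwang \cite{CFH}. In \cite{ABC},
Theorem~\ref{thm:rho} comes from a long case analysis refining that of Beheshti and
Wormleighton \cite{BW}, and part (c) is then extracted from the classifications of
Kleinschmidt \cite{Kle88} and Batyrev \cite{Bat91} in Picard ranks $2$ and $3$.
Like \cite{BW,ABC}, we project the fan to the plane along the span of the $x_i$ and
compare sums of three generators. Two changes shorten the argument. We separate the
cases according to whether two generators project to opposite directions. We also
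use the fact that a vanishing sum of generators other than $x_0+\dots+x_{n-2}$ has
at least $n$ terms, which forces certain cones to belong to the fan. The eight fans
then appear directly, and the bound on $\rho(X)$ is read off from the list.

Section~\ref{sec:background} fixes notation and proves the elementary facts about
fans that we need. Apart from textbook toric geometry and the Hodge index theorem,
we rely only on the two results of Batyrev in Proposition~\ref{prop:Bat}.
Theorem~\ref{thm:ch2} is proved in Section~\ref{sec:ch2}.
Sections~\ref{sec:rho} and~\ref{sec:class}, which are independent of
Section~\ref{sec:ch2}, contain the proofs of Theorems~\ref{thm:rho}
and~\ref{thm:class}.

\section{Primitive collections}\label{sec:background}

\subsection{Notation and background}

Throughout, $X$ is a smooth complex projective toric variety of dimension $n\geq2$,
with lattice $N$ and fan $\Sigma$ in $N_\QQ$; see \cite{CLS}. A \emph{generator} is
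the primitive vector on a ray of $\Sigma$. We write $G(\Sigma)$ for the set of
generators, $G(\tau)$ for those in a cone $\tau$, and $V(v)$ for the divisor of a
generator $v$. A set of generators \emph{spans a cone} if its nonnegative span,
denoted $\langle\,\cdot\,\rangle$, belongs to $\Sigma$. We have
$|G(\Sigma)|=n+\rho(X)$, and the Euler sequence \cite[Theorem 8.1.6]{CLS} gives
\begin{equation}\label{eq:ch2}
2\ch_2(X)=\sum_{v\in G(\Sigma)}V(v)^2 .
\end{equation}

Sums of generators may have repeated terms. We call such a sum \emph{reduced} if
its terms span a cone. Since $\Sigma$ is regular and complete, each $w\in N$ has
exactly one expression as a reduced sum. Let $\ell(w)$ be its number of terms.

A \emph{primitive collection} is a minimal set $P$ of generators not spanning a
cone. Its \emph{primitive relation} $r(P)$ has the sum of the elements of $P$ on the
left, and the reduced expression of that vector on the right. Both $P$ and $r(P)$
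are called \emph{centrally symmetric} if the sum is $0$.

\begin{Prop}\label{prop:Bat}\leavevmode
\begin{enumerate}
\item (\cite[Proposition 3.2]{Bat91}) The fan $\Sigma$ has a centrally symmetric
primitive collection.
\item (\cite[Proposition 2.3.6]{Bat99}) The variety $X$ is Fano if and only if
every primitive relation has more terms on the left than on the right.
\end{enumerate}
\end{Prop}

\subsection{Centrally symmetric collections}

By definition, $m(X)+1$ is the least cardinality of a centrally symmetric primitive
collection.

\begin{Lem}\label{lem:span}
Let $P=\{x_0,\dots,x_m\}$ be a centrally symmetric primitive collection, and let
$\Gamma=\Span P$. The cones spanned by the proper subsets of $P$ cover $\Gamma$ and
form the fan of $\PP^m$ in it. If some generators span a cone and have a linear
combination with positive coefficients in $\Gamma$, then they all belong to $P$.
\end{Lem}

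\begin{proof}
By subtracting a multiple of $r(P)$, any vector of $\Gamma$ can be written as
$\sum\lambda_ix_i$ with $\min\lambda_i=0$. Since $x_1,\dots,x_m$ is part of a basis
of $N$, this proves the first claim. The second follows because a vector lies in
the relative interior of only one cone of $\Sigma$.
\end{proof}

In particular $G(\Sigma)\cap\Gamma=P$, and $m=n$ if and only if $X\simeq\PP^n$.

\subsection{Relations on toric Fano manifolds}

In this subsection $X$ is Fano. This means that for each maximal cone $\sigma$, the
integral linear form $u_\sigma$ equal to $1$ on $G(\sigma)$ is at most $0$ on all
other generators. Equivalently, the maximal cones of $\Sigma$ are the cones over
the facets of the convex hull of $G(\Sigma)$. So $G(\Sigma)\subset N$ determines $X$.

\begin{Lem}\label{lem:length}
If $w=v_1+\dots+v_k$ is a sum of generators that is not reduced, then $\ell(w)<k$.
\end{Lem}

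\begin{proof}
Take a maximal cone $\sigma\ni w$. Some $v_i$ is outside $\sigma$, so
$\ell(w)=u_\sigma(w)<k$.
\end{proof}

The next lemma is usually obtained by combining \cite[Theorem 2.4]{Rei83} with
\cite[Corollary 4.4]{Cas03b}. We prove it by comparing adjacent facets, a standard
technique for Fano polytopes (see for instance \cite{Nil05}).

\begin{Lem}\label{lem:exchange}
Let $v_1+\dots+v_k=w_1+\dots+w_{k-1}$ be a relation among generators with no term
common to both sides, and let $\tau\in\Sigma$ contain all the $w_j$. Then the $v_i$
are distinct, and $\big(G(\tau)\cup\{v_1,\dots,v_k\}\big)\setminus\{v_i\}$ spans a
cone for every $i$.
\end{Lem}

\begin{proof}
We may assume that $\tau$ is maximal. Since $\sum u_\tau(v_i)=k-1$, after
renumbering we have $v_1,\dots,v_{k-1}\in\tau$ and $v_k\notin\tau$. This settles
$i=k$. For $i<k$, let $\tau'$ be the other maximal cone containing
$G(\tau)\setminus\{v_i\}$, and let $\mu$ be the number of times $v_i$ occurs in the
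relation. Applying $u_{\tau'}$ to the relation gives
\[
1\geq u_{\tau'}(v_k)=\mu\big(1-u_{\tau'}(v_i)\big)\geq\mu .
\]
Hence $\mu=1$ and $v_k\in\tau'$.
\end{proof}

As in \cite{ABC}, two generators are \emph{opponents} if they do not span a cone.
Suppose that $m(X)>1$, so that no two generators add up to $0$. By
Lemma~\ref{lem:length}, two generators are then opponents exactly when their sum is
a generator. As reduced expressions are unique, we get:
\begin{itemize}
\item[$(*)$] if $v+w=v'+w'$ is a relation among generators and $v\notin\{v',w'\}$,
then the common value is a generator, and each side is a sum of two opponents.
\end{itemize}

\begin{Lem}(cf.\ \cite[Lemma 3.3]{Cas03})\label{lem:opponent}
If $m(X)>1$, then no generator has two opponents.
\end{Lem}

\begin{proof}
Let $y\neq y'$ be opponents of $x$, and consider the generators $z=x+y$ and
$z'=x+y'$. By $(*)$, the vector $w=y+z'=y'+z$ is a generator, and $y,z'$ are
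opponents. Lemma~\ref{lem:exchange}, applied in turn to $y+z'=w$, to $y'+z=w$ and to
$x+y=z$, yields the cones $\langle w,z'\rangle$, $\langle w,z',z\rangle$ and
$\langle z,z',y\rangle$ of $\Sigma$. The last one contains both $y$ and $z'$, a
contradiction.
\end{proof}

\begin{Cor}\label{cor:hyperplane}
Suppose that $m(X)>1$ and that a hyperplane of $N_\QQ$ is a union of cones of
$\Sigma$. Then there is exactly one generator strictly on each side of it, and the
sum of these two is a generator lying in the hyperplane.
\end{Cor}

\begin{proof}
Each side contains a generator, by completeness. A cone of $\Sigma$ cannot meet both
sides, since its relative interior would then meet the hyperplane. So generators on
different sides are opponents, and Lemma~\ref{lem:opponent} leaves one on each
side. Their sum is a generator different from both.
\end{proof}

\section{Toric manifolds with positive second Chern character}\label{sec:ch2}

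Let $X\not\simeq\PP^n$ be a projective toric manifold, not necessarily Fano. Fix a
centrally symmetric primitive collection $P=\{x_0,\dots,x_m\}$, with span $\Gamma$.
By Lemma~\ref{lem:span}, $m<n$.

\begin{Constr}\label{constr}
Choose a subspace $\Lambda\subset N_\QQ$ of dimension $m+1$ containing $\Gamma$.
Let $W$ be the complete, possibly singular, toric variety with lattice
$N\cap\Lambda$ and fan $\Sigma_W=\{\sigma\cap\Lambda\mid\sigma\in\Sigma\}$, and let
$\varphi\colon W\to X$ be the natural morphism. The hyperplane
$\Gamma\subset\Lambda$ is a union of cones of $\Sigma_W$, so the quotient map
$\Lambda\to\Lambda/\Gamma$ defines a morphism $g\colon W\to\PP^1$.

By Lemma~\ref{lem:span}, the cones contained in $\Gamma$ define open subsets
\[
W^\circ=g^{-1}(\CC^*)\simeq\PP^m\times\CC^*\subset W
\qquad\text{and}\qquad
\PP^m\times(\CC^*)^{n-m}\subset X,
\]
and $\varphi$ embeds the first in the second. On $W^\circ$, the Cartier divisors
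$D_k=\varphi^*V(x_k)$ are the coordinate hyperplanes of $\PP^m$ times $\CC^*$. The
divisors $\varphi^*V(v)$ with $v\notin P$ do not meet $W^\circ$.

For distinct $p,q\in\{0,\dots,m\}$, let $S_{pq}\subset W$ and $C_q\subset W$ be the
orbit closures given by the cones $\langle P\setminus\{x_p,x_q\}\rangle$ and
$\langle P\setminus\{x_q\}\rangle$. Thus $S_{pq}=S_{qp}$ is the surface swept out by
a coordinate line of $\PP^m$, and $C_q$ is the curve swept out by a coordinate point.
\end{Constr}

The fibers of $g$ over $0$ and $\infty$ do not disturb the incidences between these
subvarieties.

\begin{Lem}\label{lem:incidence}
For $p\neq q$ we have $D_p\cdot S_{pq}=C_q$ as cycles, and $D_q\cdot C_q=0$.
\end{Lem}

\begin{proof}
Suppose that the support function of $V(x_k)$ is nonzero on a ray
$\sigma\cap\Lambda$ of $\Sigma_W$. Then $x_k\in\sigma$. Since also $x_k\in\Lambda$,
the ray is $\langle x_k\rangle$. Hence $D_k$ is the prime divisor of $W$ given by
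this ray. By the orbit--cone correspondence, $D_p\cap S_{pq}=C_q$ as sets, and the
multiplicity is $1$, as one sees on $W^\circ$. No cone contains $P$, so
$D_q\cap C_q=\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ch2}]
A general fiber $F$ of $S_{pq}\to\PP^1$ is a line in $\PP^m$, and $F^2=0$. By the
Hodge index theorem on a resolution of $S_{pq}$, every Cartier divisor $L$ on $W$
with $L\cdot F=0$ satisfies $L^2\cdot S_{pq}\leq0$. This applies to
$L=\varphi^*V(v)$ for $v\notin P$, so \eqref{eq:ch2} gives
\begin{equation}\label{eq:drop}
2\,\varphi^*\!\ch_2(X)\cdot S_{pq}\ \leq\ \sum_{k=0}^m D_k^2\cdot S_{pq}.
\end{equation}
It also applies to $L=D_k-D_p$. Expanding the square and using
Lemma~\ref{lem:incidence}, we find
\begin{equation}\label{eq:hodge}
D_k^2\cdot S_{pq}\ \leq\ 2\,D_k\cdot C_q-D_p\cdot C_q \qquad (0\leq k\leq m).
\end{equation}
Below, $\sum_{p\neq q}$ runs over ordered pairs. As $D_q\cdot C_q=0$, we may put
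\[
t=\sum_{p\neq q}D_p\cdot C_q=\sum_{k,q}D_k\cdot C_q .
\]
For $k=q$, inequality \eqref{eq:hodge} reads $D_q\cdot C_p+D_p\cdot C_q\leq0$.
Therefore $t\leq0$. Now substitute \eqref{eq:hodge} into \eqref{eq:drop} and add
over all pairs:
\[
2\sum_{p\neq q}\varphi^*\!\ch_2(X)\cdot S_{pq}\ \leq\ 2mt-(m+1)t=(m-1)t\ \leq\ 0 .
\]
Each $S_{pq}$ maps birationally onto a surface in $X$. By the projection formula,
$\ch_2(X)\cdot\varphi(S_{pq})\leq0$ for at least one pair $p\neq q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rho}}\label{sec:rho}

In this section $X$ is Fano, $m(X)\geq3$, and $P=\{x_0,\dots,x_{n-2}\}$ is a
centrally symmetric primitive collection. In particular $|P|\geq4$. We set
\[
\Gamma=\Span P,\qquad A=G(\Sigma)\setminus P,\qquad
\pi\colon N\to N/(N\cap\Gamma)\simeq\ZZ^2 .
\]
Then $|A|=\rho(X)+1$, and no element of $A$ is sent to $0$ by $\pi$.
Theorem~\ref{thm:rho} is contained in the following two statements.

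\begin{Lem}\label{lem:short}
The only centrally symmetric primitive collection is $P$. If $a\in A$ and
$a+v_1+\dots+v_k=0$ for some generators $v_i$, then $k\geq n-1$. If moreover
$k=n-1$, then the $v_i$ span a cone.
\end{Lem}

\begin{proof}
Let $Q$ be a centrally symmetric primitive collection. Its span has dimension at
least $3$, so it contains a nonzero vector of $\Gamma$. By Lemma~\ref{lem:span},
applied to $Q$ and then to $P$, there is some $x\in P\cap Q$. Both
$P\setminus\{x\}$ and $Q\setminus\{x\}$ give the reduced expression of $-x$, so
$Q=P$.

The terms of a nonempty vanishing sum of generators do not span a cone, so they
include a primitive collection. Replacing that collection with the right side of
its primitive relation shortens the sum, by Lemma~\ref{lem:length}. The new sum is
nonempty unless the old one was $r(P)$. Repeating this step, we must arrive at
$r(P)$. So every other nonempty vanishing sum has at least $n$ terms. Hence
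$\ell(-a)\geq n-1$ for $a\in A$, and both remaining claims follow from
Lemma~\ref{lem:length}.
\end{proof}

\begin{Prop}\label{prop:list}
The generators can be labelled so that $x_1,\dots,x_{n-2},a,c$ is a basis of $N$
and one of the following holds.
\[
\begin{array}{c|l|l}
\text{type}&A&\text{relations}\\ \hline
1&a,b,c&a+b+c=x_0\\
2&a,b,c&a+b+c=x_0+x_1\\
3&a,b,c&a+b+c=2x_0\\ \hline
4&a,b,c,d&a+b=x_0,\quad c+d=x_0\\
5&a,b,c,d&a+b=x_0,\quad c+d=x_1\\
6&a,b,c,d&a+b=x_0,\quad c+d=a\\ \hline
7&a,b,c,d&a+b+c=x_0,\quad c+x_0=d\\
8&a,b,c,d&a+b+c=x_0,\quad c+x_1=d
\end{array}
\]
\end{Prop}

Call two elements of $A$ \emph{antiparallel} if their images under $\pi$ are
negative multiples of each other. By Lemma~\ref{lem:span}, antiparallel generators
are opponents.

\subsection{First case: there is an antiparallel pair}

\begin{proof}[Proof of Proposition~\ref{prop:list} in the first case]
Let $a,b$ be antiparallel. If the generator $a+b$ were in $A$, it would be
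antiparallel to $a$ or to $b$, contrary to Lemma~\ref{lem:opponent}. So we may
assume that $a+b=x_0$.

For every $j$, each of $a$ and $b$ spans a cone together with $P\setminus\{x_j\}$.
For $j\neq0$ this is Lemma~\ref{lem:exchange}. For $j=0$ it is
Lemma~\ref{lem:short}, applied to $a+b+x_1+\dots+x_{n-2}=0$. These cones cover the
hyperplane $\Gamma+\QQ a$. By Corollary~\ref{cor:hyperplane}, $A=\{a,b,c,d\}$ with
$c+d\in P\cup\{a,b\}$. After relabelling, this is type 4, 5 or 6. The two maximal
cones containing $\langle x_1,\dots,x_{n-2},a\rangle$ are obtained by adding $c$ and
$d$ respectively, which gives the required basis.
\end{proof}

\subsection{Second case: there is no antiparallel pair}

As in \cite[\S3]{BW}, we apply Proposition~\ref{prop:Bat}(1) to an orbit closure.
The cone $\langle x_1,\dots,x_{n-2}\rangle$ defines a smooth toric surface whose ray
generators lie in $\pi(A)$. No two of them add up to $0$. So there are
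$e_1,e_2,e_3\in\pi(A)$ with $e_1+e_2+e_3=0$, any two of which form a basis of
$\ZZ^2$. The rays $\langle-e_i\rangle$ do not meet $\pi(A)$, and hence
\[
A=A_1\sqcup A_2\sqcup A_3,\qquad
A_i=\{v\in A\mid \pi(v)\in\langle-e_j,-e_k\rangle\}\ \text{ for }\{i,j,k\}=\{1,2,3\}.
\]

Fix $a,b\in A$ with $\pi(a)=e_1$ and $\pi(b)=e_2$, and put
\[
s(c)=a+b+c\qquad\text{for }c\in A_3 .
\]
We have $\pi(c)=-\alpha e_1-\beta e_2$ with integers $\alpha,\beta\geq1$, so
$\alpha a+\beta b+c\in\Gamma$. By Lemma~\ref{lem:span} the sum $a+b+c$ is not
reduced, and by Lemma~\ref{lem:short} it is not $0$. Thus $\ell(s(c))\in\{1,2\}$.
The next lemma is a variant of an observation in \cite[\S4]{BW} and
\cite[Lemma 4.3]{ABC}.

\begin{Lem}\label{lem:two}
If $c\in A_3$ and $\ell(s(c))=2$, then $s(c)\in\Gamma$.
\end{Lem}

\begin{proof}
Write $a+b+c=v+w$ with $\tau=\langle v,w\rangle\in\Sigma$. If the two sides share a
term, cancel it; this can happen only once, as generators are nonzero. Among the
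terms remaining on the left, take one whose coefficient in $\alpha a+\beta b+c$ is
least, and use the relation to eliminate it from that expression. The result is a
nonnegative combination of generators, in which $v$ and $w$ have positive
coefficients. These generators span a cone, by Lemma~\ref{lem:exchange} applied
with $\tau$. Lemma~\ref{lem:span} now gives $v,w\in P$.
\end{proof}

\begin{Lem}\label{lem:key}
Let $c\in A_3$.
\begin{enumerate}
\item Suppose that $s(c)=x_i+x_j$, where $i=j$ is allowed. Then at most one
$d\in A_3\setminus\{c\}$ has $s(d)\in\Gamma\cup\{c\}$, and such a $d$ satisfies
$s(d)\in\{x_i,x_j\}$.
\item Suppose that $s(c)=x_i$. Then no $d\in A_3\setminus\{c\}$ has
$s(d)\in P\cup\{c\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) If $i\neq j$, then $a+b+c+\sum_{k\neq i,j}x_k=0$ has $n$ terms, so
Lemma~\ref{lem:short} shows that
\[
\tau=\langle c,\ P\setminus\{x_i,x_j\}\rangle\in\Sigma .
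\]
Let $d$ be as in the statement, write $s(d)$ as a reduced sum, and consider
\begin{equation}\label{eq:compare}
d+x_i+x_j=c+s(d).
\end{equation}
We claim that the right side is reduced. This is clear if $s(d)=c$. Otherwise, let
$J\subseteq P$ consist of $x_i$, $x_j$ and the one or two terms of $s(d)$. If
$J\neq P$, apply Lemma~\ref{lem:exchange} to $a+b+c=x_i+x_j$ and the cone
$\langle J\rangle$. If $J=P$, then $|P|\geq4$ forces the listed elements to be
distinct, and all terms on the right lie in $\tau$. This proves the claim.

Since $d$ does not occur on the right of \eqref{eq:compare}, the left side is not
reduced. By Lemma~\ref{lem:length}, $s(d)$ is a single generator. Suppose that
$s(d)\notin\{x_i,x_j\}$. Then Lemma~\ref{lem:exchange} applies to
\eqref{eq:compare}. It shows first that $i\neq j$, and then that
$G(\tau)\cup\{x_i,x_j\}$ spans a cone. This is absurd, because that set contains $P$.

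Finally, suppose that there are two such elements $d,d'$. As $s$ is injective,
$i\neq j$, and up to order $d+x_j=c=d'+x_i$. Applying Lemma~\ref{lem:exchange} to
these two relations, we can add first $x_j$ and then $x_i$ to $\tau$. Again $P$ lies
in a cone, which is absurd.

(2) Such a $d$ satisfies $d+x_i=c+s(d)$. By $(*)$, the common value is a generator
$z$, and $s(d)\neq c$. So $s(d)=x_j$ for some $j$, and $z=c+x_j$ is an element of
$A_3$ with $s(z)=x_i+x_j$. The two elements $c,d$ contradict part (1) for $z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:list} in the second case]
We first show that $s(A_3)\subset\Gamma$. If not, choose $d\in A_3$ with
$s(d)\notin\Gamma$ and with $\alpha$ minimal, where $\pi(d)=-\alpha e_1-\beta e_2$.
By Lemma~\ref{lem:two}, $c=s(d)$ belongs to $A$. Since
$\pi(c)=-(\alpha-1)e_1-(\beta-1)e_2$, we have $c\in A_3\setminus\{d\}$, and
$s(c)\in\Gamma$ by minimality. But then Lemma~\ref{lem:key} forbids $s(d)=c$.

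Thus $\pi(A_3)=\{e_3\}$. By symmetry $\pi(A_i)=\{e_i\}$ for all $i$, so the
preceding lemmas hold for any $a\in A_1$ and $b\in A_2$. Moreover,
$x_1,\dots,x_{n-2},a,c$ is a basis of $N$ for each $c\in A_3$. If every $A_i$ has
one element, then $a+b+c$ is a sum of one or two elements of $P$, and we have type
1, 2 or 3.

Otherwise we may assume that $|A_3|\geq2$. By Lemma~\ref{lem:key}(2), some
$d\in A_3$ has $\ell(s(d))=2$. Lemma~\ref{lem:key}(1), applied to this element, gives
\[
A_3=\{c,d\},\qquad d-c\in P,\qquad a+b+c\in P .
\]
As $P\cap(-P)=\varnothing$, the condition $d-c\in P$ determines which element is
$c$. Hence $a+b+c\in P$ for all $a\in A_1$ and $b\in A_2$. If $A_1$ or $A_2$ had
more than one element, then by symmetry it would contain two elements differing by
some $x_k$. We would get $x_i+x_k\in P$ for some $i$, which is impossible because
this sum is reduced. So $A=\{a,b,c,d\}$, and we have type 7 or 8.
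\end{proof}

\section{Toric Fano manifolds with \texorpdfstring{$m(X)\geq n-2$}{m(X) at least n-2}}
\label{sec:class}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Part (a) follows from Lemma~\ref{lem:span}.

(b) Let $P=\{x_0,\dots,x_{n-1}\}$ be a centrally symmetric primitive collection.
Its span is a hyperplane and a union of cones. By Corollary~\ref{cor:hyperplane},
$G(\Sigma)=P\cup\{a,b\}$ with, say, $a+b=x_0$, and $x_1,\dots,x_{n-1},a$ is a basis
of $N$. These are the generators of the blowup of $\PP^n$ along a linear
$\PP^{n-2}$. The primitive relations of that blowup are $r(P)$ and $a+b=x_0$, so it
is Fano with $m=n-1$. A toric Fano manifold is determined by its generators, and
(b) follows.

(c) We check that $X_i$ has generators of type $i$ in Proposition~\ref{prop:list},
and list its primitive relations.

Consider a bundle $\PP_S(L_0\oplus\dots\oplus L_{n-2})$ over a smooth projective
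toric surface $S$ (see \cite[\S7.3]{CLS}). Its primitive collections are
$P=\{x_0,\dots,x_{n-2}\}$ and the lifts of those of $S$. A primitive relation of
$S$ with curve class $\gamma$ lifts to the same relation with
$\sum_k(L_k\cdot\gamma)x_k$ added on the right. So for $i\leq6$, the primitive
relations of $X_i$ are $r(P)$ and the relations of type $i$. For $X_6$, note that
the relations $a+b=0$ and $c+d=a$ of $\FF_1$ have classes $f$ and $e$, on which
$e+f$ has degrees $1$ and $0$.

The variety $X_1$ is obtained from the projective space with generators
$a,b,c,x_1,\dots,x_{n-2}$ by subdividing $\langle a,b,c\rangle$ at $x_0$. Thus
$E=V(x_0)$, and in suitable coordinates $H=V(c)$ and $H'=V(x_1)$. Therefore
$X_{7+j}$, for $j=0,1$, is obtained from $X_1$ by subdividing $\langle c,x_j\rangle$
at $d=c+x_j$. Its primitive relations are $r(P)$ and
\[
a+b+c=x_0,\qquad c+x_j=d,\qquad a+b+d=x_0+x_j,\qquad d+\sum_{k\neq j}x_k=c .
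\]

These lists and Proposition~\ref{prop:Bat}(2) show that each $X_i$ is Fano, with
$m(X_i)=n-2$ and the stated Picard rank. No relabelling turns one list into
another, so the eight fans are pairwise nonisomorphic. The same holds for the
varieties, since maximal tori in their automorphism groups are conjugate.

Conversely, let $X$ be a toric Fano manifold with $m(X)=n-2\geq3$. Each type in
Proposition~\ref{prop:list} expresses all generators in terms of a basis of $N$.
So $X$ has the same generators as some $X_i$, and $X\simeq X_i$ because both are Fano.
\end{proof}

\end{document}
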